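# Sharp local smoothing without symmetry: degenerate closed geodesics and Coxeter numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Christianson and Metcalfe found the sharp local smoothing estimate for the Schrödinger equation on a family of surfaces of revolution with degenerate trapping. We determine the sharp gain on every oriented asymptotically conic surface whose trapped set consists of finitely many closed geodesics, not all hyperbolic. No symmetry or smallness is assumed. A non-hyperbolic closed geodesic allows a positive gain exactly when the Hamiltonian of its return map has a degenerate simple (ADE) singularity that is not an extremum. The gain is then $2/(N+2)$ derivatives, endpoint included, where $N$ is the Coxeter number of the singularity.

## 1. Introduction

Throughout, $(X,g)$ is a smooth, complete, oriented Riemannian surface. Local smoothing with gain $\sigma$ is the estimate
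$$\int_0^T\|\chi e^{it\Delta}u_0\|_{H^\sigma}^2\,dt\le C\|u_0\|_{L^2}^2,\qquad \chi\in C_c^\infty(X).\tag{1}$$

### Previous results

On asymptotically Euclidean manifolds, the gain $1/2$ holds exactly when there is no trapping [Doi]. A hyperbolic closed geodesic costs an arbitrarily small loss [Bu, Ch1, Da]. For degenerate trapping the following results are known.

* Christianson and Wunsch [CW] obtained the sharp gain $1/(m+1)$ on a surface of revolution with a neck of order $2m$.
* Christianson and Metcalfe [CM] allowed a neck of order $2m_1$ and an inflection of order $2m_2+1$. They obtained the sharp gain $\min\{1/(m_1+1),\,2/(2m_2+3)\}$.
* Christianson [Ch2] treated general warped products, and Christianson and Nowak [CN] treated multi-warped products. These works also rely on separation of variables.
* Christianson and Muckerman [CMu] treated small non-symmetric conformal perturbations of the surfaces of [CW]. They obtained the gain $1/(m+1)-\epsilon$, under a flatness condition on the perturbation that depends on $\epsilon$. They excluded inflections and left open whether the $\epsilon$ can be removed.

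To my knowledge, no sharp estimate was known for degenerate trapping without separation of variables.

### The type of a closed geodesic

Let $\gamma$ be a primitive closed geodesic and $\kappa$ its Poincaré map. We use the Birkhoff–Takens normal form [Ta, AKN, GG]. There are symplectic coordinates $\zeta=(x,\xi)$ in which
$$\kappa\ \text{ and }\ \mathcal R\circ\exp X_H\ \text{ have the same Taylor series at }0.\tag{2}$$
Here $\mathcal R$ is a rotation of finite order $k$, the function $H=O(|\zeta|^2)$ is smooth and $\mathcal R$-invariant, and $X_H$ is its Hamilton field. There are three cases.

* If $\gamma$ is hyperbolic, then $k\le2$ and $H=cx\xi+O(|\zeta|^3)$ with $c\neq0$.
* If $d\kappa(0)$ is conjugate to an irrational rotation, then $k=1$ and $H$ has a nondegenerate extremum.
* Otherwise the eigenvalues of $d\kappa(0)$ are roots of unity, and we call $\gamma$ *degenerate*. The Hessian of $H$ is then singular, and $kX_H$ is the unique formal logarithm of $\kappa^k$ with nilpotent linear part.

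We say that $\gamma$ is **of ADE type** if it is degenerate and $H$ has at $0$ a simple singularity, in Arnold's sense [AGV], that is not a local extremum. The simple singularities have the following principal parts $H_0$, where $c_1c_2\ne0$.

| Type | $H_0$ | Coxeter number $N$ | $2/(N+2)$ |
|---|---|---|---|
| $A_n$, $n\ge2$ | $c_1\xi^2+c_2x^{n+1}$ | $n+1$ | $2/(n+3)$ |
| $D_n$, $n\ge4$ | $c_1x\xi^2+c_2x^{n-1}$ | $2n-2$ | $1/n$ |
| $E_6$ | $c_1\xi^3+c_2x^4$ | $12$ | $1/7$ |
| $E_7$ | $c_1\xi^3+c_2x^3\xi$ | $18$ | $1/10$ |
| $E_8$ | $c_1\xi^3+c_2x^5$ | $30$ | $1/16$ |

The only extrema in this list are the $A_n$ with $n$ odd and $c_1c_2>0$. Define
$$\sigma(\gamma)=\begin{cases}1/2&\text{if }\gamma\text{ is hyperbolic},\\ 2/(N+2)&\text{if }\gamma\text{ is of ADE type},\\ 0&\text{otherwise.}\end{cases}$$

### New results

We call $X$ *asymptotically conic* if, outside a compact set, it is a finite union of ends $(r_0,\infty)\times S^1$, with $r_0>1$, on which
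$$g=dr^2+A(r,\theta)^2d\theta^2,\qquad A\ge cr,\quad \partial_rA\ge c>0,\quad|\partial_r^j\partial_\theta^lA|\le C_{jl}r^{1-j}.$$
We extend $r$ smoothly to $X$, with $1\le r\le r_0$ off the ends. A geodesic is *trapped* if it lies in a compact set.

**Theorem A.** *Let $X$ be asymptotically conic. Suppose that its trapped geodesics are finitely many closed geodesics, not all hyperbolic, and let $\sigma$ be the minimum of $\sigma(\gamma)$ over them. Then for $\nu>1/2$ and $T<\infty$,*
$$\int_0^T\|r^{-\nu}e^{it\Delta}u_0\|^2_{H^\sigma}\,dt\le C\|u_0\|_{L^2}^2,\tag{3}$$
*and (1) fails for every larger gain. If $\sigma>0$, then for large $\lambda$ and all real $\epsilon\ne0$,*
$$\|r^{-\nu}(-\Delta-\lambda^2-i\epsilon)^{-1}r^{-\nu}\|_{L^2\to L^2}\le C\lambda^{-2\sigma},\tag{4}$$
*and this rate is optimal.*

Theorem A follows from two results that hold on any surface.

**Theorem B.** *Let $Y\subset X$ be compact, and let $Y'$ be a relatively compact open neighbourhood of $Y$. Suppose that the complete geodesics contained in $Y$ are finitely many closed geodesics, and that the minimum $\sigma$ of $\sigma(\gamma)$ over them lies in $(0,1/2)$. Then for large $\lambda$ and all $u\in H^2_{\rm loc}(X)$,*
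$$\lambda^{\sigma}\|u\|_{L^2(Y)}\le C\lambda^{-\sigma}\|(\Delta+\lambda^2)u\|_{L^2(Y')}+C\lambda^{1/2}\|u\|_{L^2(Y'\setminus Y)}.\tag{5}$$
*This applies in particular to every sufficiently thin closed tube $Y$ around a geodesic of ADE type.*

**Theorem C.** *Let $\gamma$ be a non-hyperbolic closed geodesic. Put $\sigma=\sigma(\gamma)$ if $\gamma$ is of ADE type, and otherwise let $\sigma\in(0,1/2)$ be arbitrary. There are $\lambda_j\to\infty$ and smooth functions $u_j$, supported in any prescribed neighbourhood of $\gamma$, such that*
$$\|u_j\|_{L^2}=1,\qquad\|(\Delta+\lambda_j^2)u_j\|_{L^2}\le C\lambda_j^{2\sigma}.\tag{6}$$
*If $\chi=1$ near $\gamma$, then (1) fails for every gain larger than $\sigma(\gamma)$.*

The next statement extends the main theorem of [CM] directly.

**Corollary D.** *Let $g=dx^2+A(x,\theta)^2d\theta^2$ be an asymptotically conic metric on $\mathbb R\times S^1$ with $x\,\partial_xA\ge0$. Put $L(x)=\int A(x,\theta)\,d\theta$. Suppose that at each critical point $x_j$ of $L$, the function $L-L(x_j)$ vanishes to finite order $N_j$, and that $N=\max N_j\ge3$. Then (3) and (4) hold with $\sigma=2/(N+2)$, and both are sharp.*

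In [CM], $A$ is a specific function of $x$ alone and $N=\max(2m_1,2m_2+1)$. Their estimate follows by applying (3) to $\langle D_\theta\rangle^{1-\sigma}u_0$ and adding their elementary commutator estimate away from the trapped circles.

Section 7 also removes the $\epsilon$ from the gain in [CMu], and shows that every type in the table occurs in Theorems B and C. I do not claim that types $D$ and $E$ occur under the global hypothesis of Theorem A.

### Method and notation

We reduce to a periodic evolution equation in one variable, in the spirit of quantum monodromy [SZ], and rescale anisotropically as in [CW, CM]. A commutator estimate of radial-point type (compare [Me]) gives compactness. A failure of (5) then produces a Schwartz eigenfunction of the Weyl quantization of $H_0$, and we show that none exists. Related normal forms for singular one-dimensional Hamiltonians appear in [CdV].

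We write $D=-i\partial$ and $\{a,b\}=X_ab=a_\xi b_x-a_xb_\xi$. The semiclassical Weyl quantization is $a^w$, and $\operatorname{Op}(a)$ is the Weyl quantization with $h=1$. "Flat" means vanishing to infinite order at $0$. Standard semiclassical calculus is used as in [Zw].

## 2. The return map

We give $x,\xi$ positive weights $\alpha_1,\alpha_2$ with $\alpha_1+\alpha_2=1$. The monomial $x^j\xi^l$ has weight $j\alpha_1+l\alpha_2$.

**Lemma 1.** *Let $\gamma$ be degenerate.*

1. *If $H$ is simple, the coordinates in (2) and the weights can be chosen so that the Taylor series of $H$ is $H_0$, of weight $d=2N/(N+2)\in(1,2)$, plus monomials of larger weight.*
2. *Otherwise, for any $d<2$, they can be chosen so that all Taylor monomials of $H$ have weight at least $d$.*

*If $k\ge3$, one can take $\alpha_1=\alpha_2=1/2$.*

*Proof.* We follow Arnold's classification [AGV], using only linear symplectic maps and shears $(x,\xi)\mapsto(x,\xi+\varphi(x))$.

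If $k\ge3$, invariance and degeneracy force the quadratic part of $H$ to vanish. After a rotation the cubic part is $c(x^3-3x\xi^2)$. This gives $D_4$ if $c\ne0$ and case 2 if $c=0$.

Now let $k\le2$. In case 1 we take $(\alpha_1,\alpha_2)/d$ equal to
$$\Big(\tfrac1{n+1},\tfrac12\Big),\quad\Big(\tfrac1{n-1},\tfrac{n-2}{2n-2}\Big),\quad\Big(\tfrac14,\tfrac13\Big),\quad\Big(\tfrac29,\tfrac13\Big),\quad\Big(\tfrac15,\tfrac13\Big)$$
for $A_n,D_n,E_6,E_7,E_8$ respectively. Each pair has sum $\frac12+\frac1N=\frac1d$.

Suppose the Hessian has rank one, with quadratic part $c_1\xi^2$. Solve $H_\xi(x,\varphi(x))=0$ and apply the corresponding shear. This gives $H=(c_1+O(|\zeta|))\xi^2+V(x)$. If $k=2$, then $\varphi$ is odd, so the shear commutes with $\mathcal R=-I$. If $V$ vanishes to order $n+1$, the type is $A_n$. If $V$ is flat, the weights of $A_n$ with $n$ large give case 2.

Suppose the Hessian vanishes. If the cubic part also vanishes, as it must when $k=2$, the weights $(\frac12,\frac12)$ give case 2. Otherwise a linear symplectic map makes the cubic part either $c_1x\xi^2+cx^3$ or $c_1\xi^3$, with $c_1\ne0$.

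In the first alternative, shears by multiples of $x^{j-1}$ successively remove the monomials $x^j\xi$ for $j\ge3$. By Borel's lemma, one smooth shear removes them all. If $H(x,0)$ now vanishes to order $n-1$, the type is $D_n$. If it is flat, the weights of $D_n$ with $n$ large give case 2.

In the second alternative, the type is $E_6$, $E_7$ or $E_8$ according to which of $x^4,x^3\xi,x^5$ is the first to occur. If none occurs, all monomials have weight at least $2$ for the weights $(\frac13,\frac23)$. ∎

**Lemma 2.** *For each $j\in\{1,k\}$ there is a real $\tilde q\in C_c^\infty([0,j]\times\mathbb R^2)$ such that $\tilde q(s,\cdot)-H$ is flat and the Hamilton flow $\tilde\phi_s$ of $\tilde q$ satisfies $\kappa^j=\mathcal R^j\tilde\phi_j$ near $0$. Also, every symplectic germ fixing $0$ is the time-one map of a compactly supported time-dependent Hamiltonian that is $O(|\zeta|^2)$.*

*Proof.* For a symplectic germ $\Psi$, the germs $\Psi_t(\zeta)=t^{-1}\Psi(t\zeta)$ form a smooth symplectic isotopy from $d\Psi(0)$ to $\Psi$. Such an isotopy is locally Hamiltonian, and $SL_2(\mathbb R)$ is connected. This proves the second claim.

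For the first, take $\Psi=\exp(-jX_H)\mathcal R^{-j}\kappa^j$, which differs from the identity by a flat map. Then cut off the Hamiltonian of the isotopy $\exp(sX_H)\Psi_{s/j}$. ∎

## 3. The model problem

In this section $\gamma$ is of ADE type or hyperbolic, and $\tilde q$ is given by Lemma 2 with $j=k$. In the hyperbolic case, put $H_0=cx\xi$ and $\alpha_1=\alpha_2=1/2$. Let $d_0$ be the weight of $H_0$. In all cases $H_0$ changes sign and has no critical point other than $0$.

### 3.1. An escape function

Define polar coordinates by $\zeta=(\rho^{\alpha_1}\cos\vartheta,\rho^{\alpha_2}\sin\vartheta)$.

**Lemma 3.** *There is a smooth real function $Q(s,\zeta)$, equal to $\tilde q$ near $\zeta=0$ and to $H_0$ for large $\zeta$, with the following property. For every $m>0$ there is $\Theta\in C^\infty(S^1)$ such that, for every smooth function $\varphi$ on $(0,\infty)$,*
$$\{Q,\varphi(\rho)\Theta(\vartheta)\}\ge\rho^{d_0}\varphi'(\rho)\quad\text{wherever }0<\rho\varphi'\le m\varphi.\tag{7}$$

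*Proof.* Write $H_0=\rho^{d_0}f(\vartheta)$. The function $f$ has zeros, and they are all simple. Let $Q=H_0+\chi(\rho/\delta)(\tilde q-H_0)$, where $\chi$ is a cutoff equal to $1$ near $0$.

We have $dx\wedge d\xi=\omega\,d\rho\wedge d\vartheta$, where $\omega=\alpha_1\cos^2\vartheta+\alpha_2\sin^2\vartheta\le1$. Therefore
$$X_Q=\omega^{-1}\rho^{d_0-1}\big[(f'+e_1)\rho\partial_\rho-(d_0f+e_2)\partial_\vartheta\big].$$
Since $\tilde q-H_0$ has weight larger than $d_0$, the errors $e_1,e_2$ tend to zero uniformly as $\delta\to0$.

Choose $\Theta_1$ equal to $\operatorname{sgn}f'$ on small closed arcs around the zeros of $f$, and satisfying $-f\Theta_1'>0$ off these arcs. This is possible: across an interval where $f>0$, the prescribed values go from $1$ to $-1$, and the reverse holds where $f<0$.

Let $I$ be a union of slightly larger open arcs. For a fixed small $\delta$ and some $c>0$,
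$$(f'+e_1)\Theta_1\ge c\ \text{ on }I,\qquad-(d_0f+e_2)\Theta_1'\ge\begin{cases}0&\text{on }I,\\c&\text{off }I.\end{cases}$$
Set $\Theta=\sinh(M\Theta_1)$ and $\mu=\rho\varphi'/\varphi\in(0,m]$. The expression
$$\mu(f'+e_1)\Theta-(d_0f+e_2)\Theta'$$
is at least $cM\mu$ on $I$, and at least $(cM-Cm)\cosh(M\Theta_1)$ off $I$. For large $M$ it is therefore at least $\mu$ everywhere. This gives (7). ∎

Take $\varphi=\rho$ and $m=1$. The continuous function $\rho\Theta$ then increases strictly under $\kappa^k$ in a punctured neighbourhood of $0$. A full orbit that stays near $0$ must converge to $0$ in both time directions, so it is the fixed point itself.

By compactness, complete geodesics in thin tubes around $\gamma$ are close in phase space to one of the two lifts of $\gamma$. Hence a sufficiently thin tube contains no complete geodesic except $\gamma$. This proves the last sentence of Theorem B.

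### 3.2. Absence of bound states

**Lemma 4.** *In the ADE case, $\operatorname{Op}(H_0)$ has no nonzero eigenfunction in $\mathcal S(\mathbb R)$.*

*Proof.* Let $\operatorname{Op}(H_0)v=Ev$ with $0\ne v\in\mathcal S$. By symmetry $E$ is real, and $\langle[\operatorname{Op}(H_0),B]v,v\rangle=0$ for $B=x$ and $B=D$.

For $E_6$ and $E_8$, the choice $B=x$ gives $\|v'\|=0$. For $D_n$ with $n$ even and $c_1c_2>0$, the choice $B=D$ gives
$$c_1\|v'\|^2+(n-1)c_2\int x^{n-2}|v|^2\,dx=0.$$
Both are impossible. In the remaining cases, after multiplying $H_0$ by a constant and possibly replacing $\zeta$ by $-\zeta$, we may assume $c_1=1$ and $c_2=-c<0$.

*Type $A_n$.* Here $v''+Vv=0$ with $V=E+cx^{n+1}$. For large $x$, the energy $|v'|^2+V|v|^2$ is nonnegative and has derivative $V'|v|^2\ge0$. It tends to zero, so $v=0$ for large $x$, and hence everywhere.

*Type $D_n$.* Here $(x\partial_x)^2v+Vv=0$ with $V=Ex+cx^n$. The same argument, applied to $|xv'|^2+V|v|^2$, gives $v=0$ for $x>0$. Thus $F=|v|^2+|xv'|^2$ is flat. Near $0$ the equation gives $|F'|\le CF/|x|$, so Gronwall's inequality forces $F=0$ for small $x<0$ as well. Hence $v=0$.

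*Type $E_7$.* Here $v'''+Vv'=-(\frac12V'+iE)v$ with $V=cx^3$. Put $Z=(v''+Vv,\ V^{1/2}v',\ v'')$, so that $v=(Z_1-Z_3)/V$. For $x\ge1$,
$$Z'=V^{1/2}(0,Z_3,-Z_2)+O(|Z|/x).$$
Thus $x^C|Z|^2$ is nondecreasing for some $C$. It tends to zero, so $v=0$. ∎

### 3.3. Rescaling

Let $\Lambda\ge1$ be smooth on $\mathbb R^2$, with $\Lambda=\rho$ for $\rho\ge2$. We use the Weyl–Hörmander calculus [Hö, Ch. 18; Le, Ch. 2] for the metric $\Lambda^{-2\alpha_1}dx^2+\Lambda^{-2\alpha_2}d\xi^2$. The class $S(M)$ is defined by
$$|\partial_x^j\partial_\xi^la|\le C_{jl}M\Lambda^{-j\alpha_1-l\alpha_2}.$$
Each successive term in the composition formula gains a factor $\Lambda^{-1}$.

Let $\mathcal H^t$, with norm $\|\cdot\|_t$, be the Sobolev space of the weight $\Lambda^t$. Then $\mathcal H^0=L^2$ and $\bigcap_t\mathcal H^t=\mathcal S$, and the embeddings between these spaces are compact. The sharp Gårding inequality states that $\langle\operatorname{Op}(a)y,y\rangle\ge-C\|y\|_{-1/2}^2$ if $0\le a\in S(1)$.

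Write $a_h(x,\xi)=a(h^{\alpha_1}x,h^{\alpha_2}\xi)$. Let $T_h$ be the unitary dilation with $T_ha^wT_h^{-1}=\operatorname{Op}(a_h)$. Taylor's formula gives the following, for any choice of weights.

**(S)** If $a$ is smooth, is constant outside a compact set, and has only Taylor monomials of weight at least $t\ge0$, then $h^{-t}a_h$ is bounded in $S(\Lambda^t)$ for $0<h\le1$.

It follows that $Q^h:=h^{-d_0}Q_h$ is bounded in $S(\Lambda^{d_0})$. Moreover, $\operatorname{Op}(Q^h)\eta\to\operatorname{Op}(H_0)\eta$ for $\eta\in\mathcal S$, uniformly in $s$. By scaling, (7) also holds for $Q^h$.

### 3.4. The main estimate

Let $\|\cdot\|_*$ denote the norm of $L^2([0,k]\times\mathbb R)$. A *small cutoff* is a function $\psi\in C_c^\infty(\mathbb R^2)$ supported in a sufficiently small neighbourhood of $0$, independent of $h$.

**Proposition 5.** *Let $d=d_0$ in the ADE case, and let $d\in(1,2)$ be arbitrary in the hyperbolic case. Put $\beta=(d-1)/2$. Along a sequence $h\to0$, let $v\in H^1([0,k];L^2(\mathbb R))$ and $f=(hD_s+\tilde q^w)v$ satisfy:*

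* (a) $\sup_s\|v(s)\|=O(1)$ *and* $\|f\|_*=O(h)$;
* (b) $\|\psi^wf\|_*=o(h^d)$ *for all small cutoffs* $\psi$;
* (c) $\|b^wv\|_*=o(h^\beta)$ *for all* $b\in C_c^\infty(\mathbb R^2\setminus0)$;
* (d) $\|\psi^w(v(k)-z_hv(0))\|=O(h)$ *for all small cutoffs* $\psi$, *where* $|z_h|=1$.

*Then $\|\psi^wv\|_*\to0$ for all small cutoffs $\psi$.*

Condition (c) extends to symbols $b\in C_c^\infty([0,k]\times(\mathbb R^2\setminus0))$. Indeed, $b^w=b^wb_1^w+O(h)$ for a suitable $b_1$ independent of $s$.

*Proof.* It suffices to take $\psi$ real, equal to $1$ near $0$, and supported in the interior of the set where $Q=\tilde q$. We may pass to subsequences.

Put $y=T_h\psi^wv$, which takes values in $\mathcal S$. Put $b=-i\{\tilde q,\psi\}$, which is supported away from $0$. Then
$$\big(h^{1-d_0}D_s+\operatorname{Op}(Q^h)\big)y=F,\qquad F=F_0+h^{1-d_0}T_hb^wv,\qquad\|F_0\|_*=o(h^{d-d_0}).\tag{8}$$
Also $y(k)=z_hy(0)+O_{L^2}(h)$. For a real symbol $G$ independent of $s$, (8) gives
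$$\int_0^k\langle i[\operatorname{Op}Q^h,\operatorname{Op}G]y,y\rangle\,ds=h^{1-d_0}\langle\operatorname{Op}(G)y,y\rangle\Big|_0^k-2\operatorname{Re}\int_0^k\langle iF,\operatorname{Op}(G)y\rangle\,ds.\tag{9}$$
We treat the ADE case in Steps 1–3 and the hyperbolic case in Step 4.

*Step 1: positivity.* Fix $m>0$, and take $\Theta$ from Lemma 3. For $R\ge1$ put
$$\varphi_R(\rho)=\rho^m\big(1+(\rho/R)^\beta\big)^{-m/\beta},\qquad M_R=\Lambda^{d-1}\varphi_R(\Lambda),\qquad B_R=\operatorname{Op}(M_R^{1/2}).$$
The weights $\varphi_R(\Lambda)$ and $M_R$ are admissible for the calculus uniformly in $R$. Let $G$ be $\varphi_R(\rho)\Theta(\vartheta)$ multiplied by a fixed cutoff that vanishes near $0$ and equals $1$ for $\rho\ge2$. For $\rho\ge2$,
$$\tfrac m2\rho^{-\beta}\le\frac{\rho\varphi_R'}{\varphi_R}=\frac m{1+(\rho/R)^\beta}\le m.$$
Hence (7) gives $\{Q^h,G\}\ge\frac m2\Lambda^{-\beta}M_R$ there.

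The commutator in (9) has a real symbol in $S(M_R)$, equal to $\{Q^h,G\}$ modulo $S(M_R\Lambda^{-1})$. Finitely many steps of the elliptic parametrix construction give
$$i[\operatorname{Op}Q^h,\operatorname{Op}G]=B_R\operatorname{Op}(a)B_R+O_{L^2\to L^2}(1),$$
where $a\in S(1)$ is real and $a\ge c\Lambda^{-\beta}-C\Lambda^{-1}$. All these bounds are uniform in $R,h,s$.

Since $\beta<1$, sharp Gårding and interpolation give
$$\langle\operatorname{Op}(a)\eta,\eta\rangle\ge c\|\eta\|_{-\beta/2}^2-C\|\eta\|^2_{-m-1}.$$
The operators $B_R:L^2\to\mathcal H^{-m-1}$ are uniformly bounded. Therefore
$$\langle i[\operatorname{Op}Q^h,\operatorname{Op}G]y,y\rangle\ge c\|B_Ry\|^2_{-\beta/2}-C\|y\|^2,\tag{10}$$
with $c,C$ independent of $R,h,s$.

*Step 2: the error terms.* Fix $R$, so that $G\in S(1)$. The boundary term in (9) is $O(h^{2-d})$, which tends to zero. The contribution of $F_0$ also tends to zero.

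Choose a real $b_1\in C_c^\infty(\mathbb R^2\setminus0)$ equal to $1$ near the supports of all the $b(s,\cdot)$. Since $\Lambda\asymp h^{-1}$ on the support of $b_h$,
$$\operatorname{Op}\big(1-(b_1)_h\big)\operatorname{Op}(\psi_h)\operatorname{Op}(G)\operatorname{Op}(b_h)=O_{L^2\to L^2}(h).$$
The remaining contribution to (9) is therefore at most
$$C_Rh^{1-d}\big(\|b^wv\|_*\|b_1^wv\|_*+h\big).$$
This tends to zero by (c), since $2\beta=d-1$. From (9) and (10) we obtain
$$\limsup_{h\to0}\int_0^k\|B_Ry(s)\|^2_{-\beta/2}\,ds\le C_m,\qquad C_m\text{ independent of }R.\tag{11}$$
The operator $B_1$ is elliptic of order $\beta$. Hence $y$ is bounded in $L^2([0,k];\mathcal H^{\beta/2})$.

*Step 3: the limit.* Pass to a subsequence along which $y(0)\rightharpoonup y_\infty$ in $L^2$. For $\eta\in\mathcal S$, (8) gives
$$h^{1-d}\langle y(s)-y(0),\eta\rangle=-i\int_0^s\langle y,\operatorname{Op}(Q^h)\eta\rangle\,ds'+o(1).\tag{12}$$
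Here we used $\operatorname{Op}(\bar b_h)\eta=O(h^\infty)$. Since $d>1$, it follows that $y(s)\rightharpoonup y_\infty$ for every $s$.

By (11) and Fatou's lemma, $k\|B_Ry_\infty\|^2_{-\beta/2}\le C_m$. Letting $R\to\infty$ gives $y_\infty\in\mathcal H^{(m+\beta)/2}$. As $m$ is arbitrary, $y_\infty\in\mathcal S$.

Taking $s=k$ in (12) gives
$$h^{1-d}(z_h-1)\langle y(0),\eta\rangle\to-ik\langle y_\infty,\operatorname{Op}(H_0)\eta\rangle.$$
If $y_\infty\ne0$, the choice $\eta=y_\infty$ shows that $h^{1-d}(z_h-1)$ converges. Then $y_\infty$ is an eigenfunction of $\operatorname{Op}(H_0)$, which contradicts Lemma 4. So $y_\infty=0$.

Compact embedding and dominated convergence now give $y\to0$ in $L^2([0,k];\mathcal H^{-1})$. Interpolating with the $\mathcal H^{\beta/2}$ bound gives $\|y\|_*\to0$.

*Step 4: the hyperbolic case.* Here $d_0=1$, and (8) and (c) give $\|F\|_*=o(h^\beta)$. Take $m=\beta/2$ and $G=\rho^m\Theta$, cut off near $0$. Since $\Lambda\le C/h$ on the support of $\psi_h$, we have $\|\operatorname{Op}(G)y(s)\|=O(h^{-m})$. So the right side of (9) tends to zero. By (7) and Gårding's inequality, $y$ is bounded in $L^2([0,k];\mathcal H^{m/2})$.

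By (8), the functions $\langle y(s),\eta\rangle$ are equicontinuous for each $\eta\in\mathcal S$. Along a subsequence, $y(s)\rightharpoonup y_\infty(s)$ for every $s$, where
$$\partial_sy_\infty+c\big(x\partial_x+\tfrac12\big)y_\infty=0,\qquad y_\infty(k)=zy_\infty(0),\quad|z|=1.$$
The finite measure $|y_\infty(0,x)|^2dx$ is thus invariant under a nontrivial dilation, so it vanishes. We conclude by compactness and interpolation as in Step 3. ∎

## 4. Proof of Theorem B

### 4.1. Quantized symplectic maps

For a real, smooth, compactly supported Hamiltonian $q(s,\zeta)=O(|\zeta|^2)$, independent of $h$, define its propagator by
$$(hD_s+q^w)U(s)=0,\qquad U(0)=I.$$
Let $\mathcal U$ be the group of unitary families generated by such propagators and by the operators $\exp(-it(|\zeta|^2)^w/2h)$, which quantize rotations.

Each $W\in\mathcal U$ has a classical map $\phi_W$ fixing $0$. Egorov's theorem for the Weyl quantization [BR] gives
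$$W^{-1}a^wW=(a\circ\phi_W)^w+h^2a_2^w,\qquad a_2\text{ bounded in }C_b^\infty,\tag{13}$$
for $a\in C_b^\infty$, uniformly over bounded propagation times. It also holds for linear $a$, by the exact identity $\partial_s(U^{-1}a^wU)=U^{-1}\{q,a\}^wU$.

**Lemma 6.** *Suppose that $W\in\mathcal U$ and that $\phi_W$ is the identity on an open disc $\mathcal D$ centred at $0$. Then there is $z(h)$ with $|z(h)|=1$ such that, for $\psi\in C_c^\infty(\mathcal D)$,*
$$W\psi^w=z(h)\psi^w+O(h),\qquad\psi^wW=z(h)\psi^w+O(h)$$
*in operator norm. One can take $z$ continuous for small $h>0$, with a limit as $h\to0$.*

*Proof.* Let $\mathcal C$ be the class of symbols that are bounded in $\mathcal S(\mathbb R^2)$ and supported in a compact subset of $\mathcal D$ modulo $O_{\mathcal S}(h^\infty)$. For $c\in\mathcal C$ and a linear form $l$, (13) gives
$$[l^w,Wc^w]=W\big((W^{-1}l^wW-l^w)c^w+[l^w,c^w]\big)=\tfrac hiW\big(\{l,c\}+hc'\big)^w,\qquad c'\in\mathcal C.\tag{14}$$
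By iteration, every $j$-fold commutator of $Wc^w$ with linear forms is $O(h^j)$. Beals's theorem [Zw, Ch. 8] then shows that $Wc^w$ has a Weyl symbol bounded in $C_b^\infty$.

Take $c=1$ near a closed disc $\mathcal D'\subset\mathcal D$, centred at $0$, whose interior contains $\operatorname{supp}\psi$. Write $Wc^w=a^w$. The left side of (14) equals $\frac hi\{l,a\}^w$. Compose (14) on the right with a cutoff that equals $1$ on $\mathcal D'$ and is supported in the interior of $\{c=1\}$. This gives $\nabla a=O(h)$ in $C^\infty(\mathcal D')$. Hence $W\psi^w=a(0)\psi^w+O(h)$. The second formula follows from (13), because $\psi\circ\phi_W=\psi$.

Let $g_h=(\pi h)^{-1/4}e^{-x^2/2h}$. Testing on $g_h$ gives $|a(0)|=1+O(h)$ and $a(0)=\langle Wg_h,g_h\rangle+O(h)$. So we may take
$$z(h)=\langle Wg_h,g_h\rangle/|\langle Wg_h,g_h\rangle|,$$
which is continuous in $h$. After the dilation $x\mapsto h^{1/2}x$, each propagator converges strongly to the propagator of the quadratic part of its Hamiltonian. This follows from Duhamel's formula on $\mathcal S$. Thus $z(h)$ has a limit. ∎

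### 4.2. Factorization near a closed geodesic

Multiply the metric by a constant so that $\gamma$ has length $1$. Fermi coordinates give a local isometry to $X$ from a strip in $(\mathbb R/\mathbb Z)_s\times\mathbb R_x$ with metric
$$J(s,x)^2ds^2+dx^2,\qquad J=1+O(x^2).$$
Extend $J$ to a positive function that is constant for large $|x|$. Put $P=-h^2\Delta-1$, and let $\tau$ be dual to $s$. Then
$$J^{1/2}PJ^{-1/2}=p^w+h^2V(s,x),\qquad p=J^{-2}\tau^2+\xi^2-1,$$
with $V$ bounded.

Choose a real $q\in C_c^\infty(\mathbb R/\mathbb Z\times\mathbb R^2)$ such that
$$q=1-J\sqrt{1-\xi^2}\quad\text{near }\zeta=0.\tag{15}$$
Near the orbit $\Gamma=\{\zeta=0,\ \tau=1\}$ we have $p=e^2p_1$, where $p_1=\tau-1+q$, $e>0$, and $e^2=2$ on $\Gamma$. The time-one map $\phi_1$ of $q$ is therefore the Poincaré map in Fermi coordinates.

Let $c$ be a real cutoff supported near $\Gamma$ and equal to $1$ in a smaller neighbourhood. The Weyl composition formula gives
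$$p_1^w(ce)^w=(c/e)^wp^w+hb_0^w+O_{L^2\to L^2}(h^2),\qquad b_0=-i\big(e\{p_1,c\}-p_1\{c,e\}\big).\tag{16}$$
In particular, $b_0$ vanishes near $\Gamma$.

Let $U(s)$ and $\tilde U(s)$ be the propagators of $q$ and $\tilde q$. By Lemma 2 there is $V_0\in\mathcal U$ such that $\phi_{V_0}\phi_1\phi_{V_0}^{-1}=\kappa$ near $0$, where $\kappa$ is written in the normal coordinates of Section 2.

### 4.3. The contradiction argument

Put $h=1/\lambda$, $d=2-2\sigma$ and $\beta=(d-1)/2$. Then (5) reads
$$\|u\|_{L^2(Y)}\le Ch^{-d}\|Pu\|_{L^2(Y')}+Ch^{-\beta}\|u\|_{L^2(Y'\setminus Y)}.\tag{17}$$
If this fails, there is a sequence $h\to0$ with
$$\|u\|_{L^2(Y)}=1,\qquad\|Pu\|_{L^2(Y')}=o(h^d),\qquad\|u\|_{L^2(Y'\setminus Y)}=o(h^\beta).$$

Let $K\subset S^*X$ be the finite union of the closed orbits lying over $Y$. By the elliptic estimate, $u=o(h^d)$ microlocally off $S^*X$. Every point of $S^*Y'\setminus K$ is joined, by a geodesic segment in $Y'$, to a point over $Y'\setminus Y$. Propagation along such a segment costs $Ch^{-1}\|Pu\|=o(h^{2\beta})$; see [DZ, Appendix E] for both estimates. Consequently
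$$\|Bu\|=o(h^\beta)\tag{18}$$
for every $B$ of order zero that is compactly supported in $Y'$ and has wavefront set disjoint from $K$.

It remains to show that $u\to0$ microlocally near each orbit $\Gamma\subset K$. If $\Gamma$ is of ADE type, replace $d$ by $2-2\sigma(\gamma)\le d$, and change $\beta$ accordingly. This only weakens the bounds above.

Let $\tilde u$ be the pullback of $u$ to Fermi coordinates, multiplied by $J^{1/2}$ and by a cutoff in $x$. Choose the support of $c$ so small that it meets $K$ only in $\Gamma$. Put
$$v=e^{-is/h}(ce)^w\tilde u.$$
Then $v(k)=e^{-ik/h}v(0)$, and (16) gives
$$f:=(hD_s+q^w)v=he^{-is/h}b_0^w\tilde u+o_{L^2}(h^d).$$
We check conditions (a)–(c) for $v$ and $f$.

* We have $\|f\|_*=O(h)$ and $\|v\|_*=O(1)$. Duhamel's formula gives (a).
* For a small cutoff $\psi$, the symbol $p$ does not vanish on the support of $\psi b_0$. Thus $\psi^wb_0^w\tilde u=(\psi b_0/p)^wp^w\tilde u+O(h)=O(h)$. Since $d<2$, this gives (b).
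* Condition (c) follows from (18).

Now put $V(s)=\tilde U(s)V_0U(s)^{-1}$ and $\tilde v(s)=V(s)v(s)$. Then
$$(hD_s+\tilde q^w)\tilde v=V(s)f.$$
The maps $\phi_{V(s)}$ are diffeomorphisms fixing $0$, so (13) shows that (a)–(c) also hold for $\tilde v$.

By Lemma 2, the classical map of $W=V(k)V_0^{-1}$ is the identity near $0$. Since $\tilde v(k)=e^{-ik/h}W\tilde v(0)$, Lemma 6 gives (d).

Proposition 5 and (13) now give $\|\psi^wv\|_*\to0$ for small cutoffs $\psi$. Hence $u\to0$ microlocally near $\Gamma$. Together with (18), this contradicts $\|u\|_{L^2(Y)}=1$. ∎

## 5. Proof of Theorem C

Put $d=2-2\sigma\in(1,2)$. We use §4.2, now with $\tilde q$ given by Lemma 2 for $j=1$. Let $\hat{\mathcal R}\in\mathcal U$ quantize $\mathcal R$. The construction is a variant of the Gaussian beam construction [Ra].

*Step 1: a transverse profile.* We find a unit vector $v_0$ and a continuous real function $E(h)=O(h)$ such that
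$$\sup_s\|(\tilde q^w-E)v_0\|=O(h^d),\qquad\|(1-\psi^w)v_0\|=O(h)\tag{19}$$
for every cutoff $\psi$ equal to $1$ near $0$. In addition, $v_0$ will be an eigenvector of $\hat{\mathcal R}$ with eigenvalue independent of $h$.

Suppose first that $\gamma$ is of ADE type, or is degenerate with $H$ not simple. Use the weights of Lemma 1, and take $E=0$ and $v_0=T_h^{-1}(\pi^{-1/4}e^{-x^2/2})$. Then (S) gives (19). The function $v_0$ is even, and for $k\ge3$ it is the ground state of the harmonic oscillator. So it is an eigenvector of $\hat{\mathcal R}$ as required.

In the remaining cases $k\le2$, and $\pm H\ge c|\zeta|^n$ near $0$ for some $n$ and some sign. Extend $\pm H$ to an $\mathcal R$-invariant symbol $H_1$ that is positive off $0$ and equals $1$ for large $\zeta$. Let $v_0$ be a ground state of $H_1^w$, restricted to even functions if $k=2$. Its eigenvalue $E_1(h)$ is continuous in $h$. It is $O(h)$, by sharp Gårding and by testing on a Gaussian.

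If $a\in C_b^\infty$ is flat, then
$$a^w=a_1^wH_1^w+ha_2^w+O(h^2),$$
where $a_1=a/H_1$ and $a_2$ are flat. This first gives $a^wv_0=O(h)$ for all flat $a$. Applying that bound to $a_1$ and $a_2$ gives $a^wv_0=O(h^2)$. Taking $a=\tilde q\mp H_1$ and $a=1-\psi$ proves (19) with $E=\pm E_1$.

*Step 2: closing the beam.* By (19) and Duhamel's formula,
$$\tilde U(1)v_0=e^{-iE/h}v_0+O(h^{d-1}).$$
Apply Lemma 6 to $V_0U(1)V_0^{-1}(\hat{\mathcal R}\tilde U(1))^{-1}$. For $v_1=V_0^{-1}v_0$ we obtain
$$U(1)v_1=e^{i\theta(h)}v_1+O(h^{d-1}),$$
where $\theta$ is real, bounded and continuous. By the intermediate value theorem, there is a sequence $h\to0$ with $h^{-1}+\theta(h)\in2\pi\mathbb Z$.

Along this sequence, $y(s)=e^{is/h}U(s)v_1$ satisfies $p_1^wy=0$ and $y(s+1)=y(s)+O_{L^2}(h^{d-1})$. Choose $\chi_0\in C_c^\infty(\mathbb R)$ with $\sum_j\chi_0(s-j)=1$, and set
$$u(s)=\sum_{j\in\mathbb Z}\chi_0(s-j)y(s-j).$$
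This function is periodic and has norm $1+o(1)$ on the cylinder. Since $\sum_j\chi_0'(s-j)=0$, it satisfies $p_1^wu=O(h^d)$. By (13) and (19), $(1-\psi^w)u=O(h)$.

If a symbol $a\in C_b^\infty$ vanishes near $\Gamma$, then $a=a(1-\psi)+(a\psi/p_1)p_1$ for a suitable $\psi$. Hence $a^wu=O(h)$. In particular $(c/e)^wu=2^{-1/2}u+O(h)$, and the adjoint of (16) gives $p^w(c/e)^wu=O(h^d)$.

Cut off $J^{-1/2}(c/e)^wu$ in $x$ outside the projection of $\operatorname{supp}c$, at a cost $O(h^\infty)$. Push the result forward to $X$ by summing over preimages. Different branches of $\gamma$ at a self-intersection are disjoint in phase space, so their contributions are asymptotically orthogonal. The norm therefore stays bounded below, and normalizing gives (6).

*Step 3: failure of smoothing.* Let $\chi=1$ on the supports of the $u_j$. By (6) and Duhamel's formula,
$$|\langle\chi e^{it\Delta}u_j,u_j\rangle|\ge\tfrac12\qquad\text{for }0\le t\le c\lambda_j^{-2\sigma}.$$
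Also (6) gives $\|u_j\|_{H^{-1}}\le C\lambda_j^{-1}$. By interpolation, $\|u_j\|_{H^{-\sigma'}}\le C\lambda_j^{-\sigma'}$ for $0\le\sigma'\le1$. Thus
$$\int_0^T\|\chi e^{it\Delta}u_j\|_{H^{\sigma'}}^2\,dt\ge c\lambda_j^{2(\sigma'-\sigma)}.$$
This is unbounded when $\sigma'>\sigma$. ∎

## 6. Proof of Theorem A

The optimality statements follow from Theorem C. If $\sigma=0$, then (3) is trivial. So assume $\sigma>0$ and, without loss of generality, $\nu\le1$. Put $w=r^{-\nu}$, and define $h,d,\beta$ as in §4.3.

Let $u$ be in the domain of $\Delta$, and let $(P-i\epsilon)u=f$ with $\epsilon$ real. Write $a=\|wu\|$ and $b=\|w^{-1}f\|$. Estimate (4) is equivalent to $a\le Ch^{-d}b$.

Self-adjointness gives $|\epsilon|\|u\|\le b$ and $|\epsilon|\|u\|^2\le ab$. For real $\eta$ that is bounded together with $\nabla\eta$ and $\Delta\eta$,
$$\|\eta h\nabla u\|^2=\|\eta u\|^2+\operatorname{Re}\langle f,\eta^2u\rangle+\tfrac{h^2}2\int\Delta(\eta^2)|u|^2.\tag{20}$$
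Taking $\eta=1$ and $\eta=w$ gives $\|h\nabla u\|\le\|u\|+\sqrt{ab}$ and $\|wh\nabla u\|\le C(a+b)$.

Let $F=F(r)$ vanish for $r\le r_0+1$, with $F''\ge0$ everywhere and $F''=r^{-2\nu}$ for $r\ge r_0+2$. Then
$$\nabla^2F=F''dr^2+F'A\,\partial_rA\,d\theta^2\ge0,$$
and $\nabla^2F\ge cw^2g$ for $r\ge r_0+2$. Also $\nabla F$ and $\nabla^2F$ are bounded, and $|\Delta^2F|\le Cw^2$. The Morawetz identity reads
$$2\int\nabla^2F(h\nabla u,h\nabla\bar u)=\operatorname{Re}\langle Pu,\,2\nabla F\cdot\nabla u+(\Delta F)u\rangle+\tfrac{h^2}2\int(\Delta^2F)|u|^2.$$
It holds on $C_c^\infty$ by integration by parts, and on the domain of $\Delta$ by density. By the preceding bounds, its right side is at most $Ch^{-1}b(a+b)+Ch^2a^2$.

Now apply (20) with $\eta$ equal to $w$ times a cutoff that is supported in $r\ge r_0+2$ and equals $1$ for $r\ge r_0+3$. We get
$$\|wu\|^2_{L^2(r>r_0+3)}\le Ch^{-1}b(a+b)+Ch^2a^2.$$
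Combining this with (17) for $Y=\{r\le r_0+3\}$ gives
$$a\le Ch^{-d}b+Ch^{-d/2}\sqrt{b(a+b)}+Ch^{1-\beta}a.$$
For small $h$ this yields $a\le Ch^{-d}b$, which proves (4).

By Stone's formula and (4), $\|w1_I(-\Delta)w\|\le C\int_I\mu^{-\sigma}d\mu$ for intervals $I\subset[\lambda_0^2,\infty)$, where $\lambda_0$ is large. Hence
$$B=w(1-\Delta)^{\sigma/2}1_{[\lambda_0^2,M]}(-\Delta)$$
satisfies $\|B1_I(-\Delta)\|^2\le C|I|$ for all intervals $I$, uniformly in $M$. By Kato's theorem [RS, Theorem XIII.25], this implies
$$\int_{\mathbb R}\|Be^{it\Delta}u_0\|^2\,dt\le C\|u_0\|^2.$$
Let $M\to\infty$. The low frequencies contribute at most $CT\|u_0\|^2$ on $[0,T]$.

It remains to commute $w$ past $(1-\Delta)^{\sigma/2}$. By the resolvent formula for fractional powers, the commutator has norm at most $C\int_0^\infty t^{\sigma/2}(1+t)^{-3/2}dt<\infty$. This proves (3). ∎

## 7. Examples

We use the following averaging observation. Suppose that $N\ge3$ and that, for the weights of $A_{N-1}$,
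$$q=\tfrac12\xi^2-a(s)x^N+\text{terms of higher weight}.$$
A Poisson bracket of two terms of weight at least $d$ has weight at least $2d-1>d$. Hence the formal logarithm of the return map, over a period $\ell$, has principal part
$$H_0=\tfrac\ell2\xi^2-\Big(\int_0^\ell a\,ds\Big)x^N.\tag{21}$$

**Proof of Corollary D.** Along a geodesic, $\ddot x=AA_x\dot\theta^2$, so $x^2$ is convex. On a trapped geodesic $x$ is therefore constant, and $A_x$ vanishes on that circle. By the sign condition, these circles are exactly those over the critical points $x_j$ of $L$. The critical points are isolated and lie in a compact set, so there are finitely many.

On each side of $x_j$, the function $A_x$ has a fixed sign. Thus the first derivative $\partial_x^lA(x_j,\cdot)$ that is not identically zero has a fixed sign and a nonzero integral. It follows that $l=N_j$. In Fermi coordinates,
$$J=1+a(s)x^{N_j}+O(x^{N_j+1}),\qquad\int a\,ds\ne0.$$
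If $N_j$ is even, then $xL'\ge0$ forces $x_j=0$ and $a\ge0$.

For $N_j=2$, the Jacobi equation is $y''=2ay$ with $0\le a\not\equiv0$, so the circle is hyperbolic. For $N_j\ge3$, (15) and (21) show that the circle has type $A_{N_j-1}$ and that $H_0$ changes sign. Theorem A applies. ∎

**Conformal perturbations.** Consider the metrics of [CMu],
$$e^{\epsilon f}(dx^2+A^2d\theta^2),\qquad A=(1+x^{2m})^{1/2m},\quad m\ge2.$$
Assume only that $f\in C_c^\infty$, that $|\nabla f|\le C|x|^{2m-1}$, and that $\epsilon$ is small.

Up to parametrization, the geodesics are the trajectories of $\xi^2+A^{-2}\eta^2-e^{\epsilon f}$ at energy zero. Along them,
$$\frac d{dt}(x\xi)=(2+\epsilon xf_x)\xi^2+\Big(\frac{2x^{2m}}{1+x^{2m}}+\epsilon xf_x\Big)A^{-2}\eta^2.$$
This is positive unless $x=\xi=0$. Hence $x=0$ is the only trapped geodesic.

After a constant rescaling of the metric, $f=O(x^{2m})$. The return map is generated by
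$$1-A\sqrt{e^{\epsilon f}-\xi^2}=\tfrac12\xi^2-\big(\tfrac1{2m}+O(\epsilon)\big)x^{2m}+\text{terms of higher weight}.$$
By (21) and Theorem A, the gain is exactly $1/(m+1)$.

**All types occur.** The types $A_n$ occur by (21), with $J=1+x^{n+1}$. For the others, modify the round sphere near its equator by taking
$$J=\cos x+\sum_{n=3}^Ma_n(s)x^n,\qquad s\in\mathbb R/2\pi\mathbb Z.$$
Then $d\kappa(0)=I$. By (15), the term $a_nx^n$ does not affect the terms of $H$ of degree less than $n$. It changes the term of degree $n$ by
$$-\int_0^{2\pi}a_n(s)(x\cos s+\xi\sin s)^n\,ds.$$
The $n$-th powers of linear forms span all homogeneous polynomials of degree $n$. Choosing $a_3,\dots,a_M$ successively, we can therefore prescribe all the terms of $H$ of degrees $3$ through $M$. This realizes every $D_n$, as well as $E_6$, $E_7$ and $E_8$.
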